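\documentclass[11pt]{amsart}
\usepackage{colonequals, amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{On the proportion of ordinary plane curves in characteristic two}
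\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting distribution of the $a$-number of a smooth plane curve of large degree over a fixed finite field of characteristic $2$. It is the distribution predicted by the heuristic of Cais, Ellenberg and Zureick-Brown. In particular, a random smooth plane curve over $\bF_2$ is ordinary with probability tending to $0.4194\ldots$. The proof counts symmetric determinantal representations by a closed point sieve. Over every finite field, the same count bounds the average number of rational $2$-torsion points on the Jacobian by $2+o(1)$ in even degree and $3+o(1)$ in odd degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a perfect field of characteristic $p$. The Cartier operator acts on $H^0(C,\omega_C)$, and its kernel is the space of regular differentials which are exact. The dimension of this kernel is the \textbf{$a$-number} $a(C)$. The curve is \textbf{ordinary} if $a(C)=0$, or equivalently, if its Jacobian has $p^g$ geometric points killed by $p$.

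Suppose that a finite field $\bF_q$ is fixed and that the genus grows. How often is a curve over $\bF_q$ ordinary? Cais, Ellenberg and Zureick-Brown \cite{CEZB13} defined a random principally quasi-polarized $p$-divisible group over $\bF_q$, and showed that in the limit of large dimension it has $a$-number $r$ with probability
\begin{align*}
\sigma_r\colonequals q^{-\binom{r+1}{2}}\prod_{i=1}^{\infty}\left(1+q^{-i}\right)^{-1}\prod_{i=1}^{r}\left(1-q^{-i}\right)^{-1}.
\end{align*}
They asked which families of curves follow this model. Their computations suggested that plane curves do, and that hyperelliptic curves in odd characteristic do not.

The families which have been analyzed since then all deviate from the model. Sankar \cite{San19} showed this for Artin--Schreier curves, and for superelliptic curves of prime degree in characteristic $2$. Garton, Thunder and Weir \cite{GTW24} found a different law for the curves $y^2=f(x)$ with $f$ cubefree in characteristic $3$. To our knowledge, the law $(\sigma_r)$ has not been established for any natural family of curves, and there is no $q$ for which the proportion of ordinary plane curves was known to stay away from $0$. We settle the question for plane curves in characteristic $2$.

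\begin{theorem}\label{thm:main}
Let $q$ be a power of $2$, and let $\cC_d$ be the set of smooth curves of degree $d$ in $\bP^2$ defined over $\bF_q$. For every $r\geq 0$,
\begin{align*}
\lim_{d\to\infty}\frac{\#\{C\in\cC_d \mid a(C)=r\}}{\#\cC_d}=\sigma_r.
\end{align*}
In particular, the proportion of ordinary curves in $\cC_d$ tends to $\prod_{i\geq 1}(1+q^{-i})^{-1}$.
\end{theorem}

Our method says nothing about $a$-numbers in odd characteristic. However, most of it works over any finite field, where it gives a bound of Cohen--Lenstra type.

\begin{theorem}\label{thm:torsion}
Let $q$ be any prime power. As $d\to\infty$,
\begin{align*}
\frac{1}{\#\cC_d}\sum_{C\in\cC_d}\#\Jac(C)(\bF_q)[2]\leq
\begin{cases} 2+o(1) & \text{if $d$ is even,}\\ 3+o(1) & \text{if $d$ is odd.}\end{cases}
\end{align*}
\end{theorem}

\section{Overview of the paper}\label{sect:overview}

Here we fix notation, state a finer form of Theorem~\ref{thm:main}, and describe the proof.

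Let $S=\bF_q[x,y,z]$ and $\fm=(x,y,z)$. We write $S_t$ for the space of forms of degree $t$, and $h(t)=\dim S_t$, so that $h(t)=0$ for $t<0$. The degree $d$ is always assumed to be large, and $q$ is an arbitrary fixed prime power unless we say otherwise. The uniform probability measure on $\cC_d$ is denoted by $\mu_d$. By \cite[Theorem 1.1]{Poo04}, the proportion of forms in $S_d$ which define smooth curves tends to $(1-q^{-1})(1-q^{-2})(1-q^{-3})$. Dividing by scalars, we get
\begin{align}\label{eq:poonen}
\#\cC_d=(1+o(1))(1-q^{-2})(1-q^{-3})\,q^{d(d+3)/2}.
\end{align}
We put
\begin{align*}
\gamma_n=\prod_{i=1}^{n}(1-q^{-i}) \quad\text{and}\quad \alpha(Q)=\prod_{i\geq 1}(1+Q^{-i})^{-1}=\prod_{i\geq 1\text{ odd}}(1-Q^{-i}),
\end{align*}
and note that $\gamma_n\geq\gamma_\infty>1/4$. We will need Euler's identities
\begin{align}\label{eq:euler}
\sum_{k\geq 0}\frac{Q^{-\binom{k}{2}}u^k}{\prod_{i=1}^k(1-Q^{-i})}=\prod_{i\geq 0}(1+uQ^{-i}), \qquad
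\sum_{k\geq 0}\frac{u^k}{\prod_{i=1}^k(1-Q^{-i})}=\prod_{i\geq 0}(1-uQ^{-i})^{-1},
\end{align}
where $Q>1$, and $|u|<1$ in the second one. The first identity gives
\begin{align}\label{eq:total-mass}
\sum_{r\geq 0}\sigma_r=1 \quad\text{and}\quad \sum_{r\geq 0}q^r\sigma_r=2.
\end{align}

Let $P$ be a closed point of $\bP^2$, with residue field $K_P$ of size $q_P$. A \textbf{local condition} at $P$ is one of the following requirements on a plane curve, or on its equation.
\begin{itemize}
\item The curve avoids $P$. This condition has weight $q_P^2/(q_P^2+q_P+1)$.
\item The curve passes through $P$, is smooth there, and has a prescribed tangent line defined over $K_P$. Each of these $q_P+1$ conditions has weight $1/(q_P^2+q_P+1)$.
\end{itemize}
A \textbf{configuration} $\tau$ on a finite set $\Sigma$ of closed points is a choice of one local condition at each $P\in\Sigma$. Its weight $\nu(\tau)$ is the product of the local weights. Every smooth curve satisfies exactly one configuration on $\Sigma$, and the weights of these configurations add up to $1$. Theorem~\ref{thm:main} is the case $\Sigma=\emptyset$ of the next statement.

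\begin{theorem}\label{thm:refined}
Let $q$ be a power of $2$. For every $r\geq 0$ and every configuration $\tau$,
\begin{align*}
\lim_{d\to\infty}\mu_d\big(a(C)=r \text{ and $C$ satisfies }\tau\big)=\sigma_r\,\nu(\tau).
\end{align*}
\end{theorem}

Thus the $a$-number is asymptotically independent of the points and tangent lines of $C$ over any fixed extension of $\bF_q$. For example, over $\bF_2$ the $a$-numbers $0,1,2,3$ have limiting probabilities of approximately
\begin{align*}
0.4194,\quad 0.4194,\quad 0.1398,\quad 0.0200,
\end{align*}
and these values do not change if we restrict to curves with no $\bF_2$-point.

In Theorem~\ref{thm:torsion}, the number $2$ is the average size of the $2$-torsion under the Cohen--Lenstra measure. The additional $1$ in odd degree comes from the line bundle $\cO_C((d-3)/2)$. In characteristic $2$, this bundle also accounts for the fact that almost all plane curves of large odd degree have even class number \cite{CEZB13}. We expect both bounds to be sharp, but we do not prove this. The upper bounds suffice for the following application, which follows an idea used by Ellenberg, Li and Shusterman \cite{ELS20} for hyperelliptic curves.

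\begin{corollary}\label{cor:nonvanishing}
Let $q$ be odd. The proportion of $C\in\cC_d$ with $\zeta_C(1/2)\neq 0$ is at least $2/3-o(1)$ for even $d$, and at least $1/3-o(1)$ for odd $d$.
\end{corollary}

The proofs go through \textbf{theta characteristics}, that is, isomorphism classes of line bundles $\theta$ on $C$, defined over $\bF_q$, with $\theta^{\otimes 2}\cong\omega_C$. In characteristic $2$, every curve has a canonical theta characteristic \cite{Mum71}, whose space of sections has dimension $a(C)$ (see \cite[\S 3]{SV87}). Theta characteristics of plane curves are cokernels of symmetric matrices of forms \cite{Dix02, Bea00}. Ishitsuka and Ito \cite{II17} combined these facts to show that a smooth plane curve over a perfect field of characteristic $2$ is ordinary exactly when it is cut out by the determinant of a symmetric matrix of linear forms. Our plan is to count the matrices. Counting symmetric matrices is a familiar way of studying $2$-torsion in class groups of number fields (see \cite{HSV18}). In that setting the matrices have fixed size and large entries, while ours have large size and entries of bounded degree.

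We impose smoothness of the determinant at only finitely many closed points, so the sieve produces only upper bounds. In characteristic $2$, these upper bounds add up to $1$, and this forces them to be equalities. For this reason we never have to estimate singular points of large degree.

Section~\ref{sect:matrices} passes from theta characteristics to matrices. Section~\ref{sect:standard} shows that the matrices of all but a few shapes can be ignored. In Section~\ref{sect:local}, we bound the probability that the determinant satisfies a given configuration. Section~\ref{sect:upper} assembles the upper bounds, and proves Theorem~\ref{thm:torsion} and Corollary~\ref{cor:nonvanishing}. Theorem~\ref{thm:refined} is proved in Section~\ref{sect:limit}.

\section{Counting theta characteristics with matrices}\label{sect:matrices}

By a \textbf{pair} we mean a curve $C\in\cC_d$ together with a theta characteristic $\theta$ on $C$. For each curve we fix an equation $f\in S_d$. Given a pair, consider the finitely generated graded $S$-module
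\begin{align*}
\Gamma=\bigoplus_{t\in\mathbb{Z}}H^0(C,\theta(t)).
\end{align*}
Write the degrees of its minimal generators as $(3-e_i)/2$, where $e_1\leq\cdots\leq e_N$ are odd integers. We call $e=(e_1,\ldots,e_N)$ the \textbf{type} of the pair, and let $n_b$ be the number of entries equal to $b$. A \textbf{matrix of type $e$} is a symmetric $N\times N$ matrix $M$ with $M_{ij}\in S_{(e_i+e_j)/2}$ if $e_i+e_j>0$, and $M_{ij}=0$ otherwise. In this section we bound the number of pairs of type $e$ in terms of the number of such matrices.

\subsection{Constructing the matrices.}
The following construction goes back to Dixon \cite{Dix02}; see also \cite{Bea00}. We include a proof because we need it for all types, and in characteristic $2$. Make three choices:
\begin{enumerate}
\item an isomorphism $\varphi\colon\theta^{\otimes 2}\to\cO_C(d-3)$;
\item minimal generators $s_1,\ldots,s_N$ of $\Gamma$, with $\deg s_i=(3-e_i)/2$;
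\item a symmetric matrix $A$ such that $A_{ij}\in S_{d-(e_i+e_j)/2}$ restricts to $\varphi(s_is_j)$ on $C$.
\end{enumerate}
The last choice is possible because $S/(f)=\bigoplus_t H^0(C,\cO_C(t))$.

\begin{lemma}\label{lemma:dixon}
We have $\det A\neq 0$, and $M=fA^{-1}$ is a matrix of type $e$. Its columns form a basis for the relations among $s_1,\ldots,s_N$, and $\det M\in\bF_q^{\ast}f$. In particular, $\sum e_i=d$.
\end{lemma}

\begin{proof}
The module $\Gamma$ has depth $2$ and is killed by $f$. By the Auslander--Buchsbaum formula, the relations among the $s_i$ form a free module of rank $N$. Let $M_0$ be a matrix whose columns are a homogeneous basis of this module. The entries of $M_0$ lie in $\fm$ by minimality, and those of $fM_0^{-1}$ lie in $S$.

A homomorphism $\Gamma\to S/(f)$ is given by a row vector $u$, taken modulo $f$, such that $uM_0\equiv 0 \pmod f$. Hence $b\mapsto b\,fM_0^{-1}$ is a surjection $S^N\to\Hom_S(\Gamma,S/(f))$. Its kernel is the row module of $M_0$, which lies in $\fm S^N$.

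On the other hand, $\varphi$ identifies $\theta$ with $\theta^{-1}(d-3)$, and so it identifies $\Gamma$ with $\Hom_S(\Gamma,S/(f))$ up to a shift. Under this identification $s_i$ becomes the $i$-th row of $A$. Therefore $A=U\cdot fM_0^{-1}$ for a matrix $U$ over $S$ which is invertible modulo $\fm$. Since $\det U=f^{-N}\det A\det M_0$ is homogeneous, it is a nonzero constant. It follows that $M=M_0U^{-1}$ has entries in $\fm$ and has the same column module as $M_0$. It is symmetric because $A$ is, and $M_{ij}$ is homogeneous of degree $(e_i+e_j)/2$ by Cramer's rule. Finally, the cokernel of $M$ on $\bP^2$ is a line bundle on $C$, so the divisor of $\det M$ is $C$.
\end{proof}

We say that the matrices $M$ obtained in this way are \textbf{associated} with $(C,\theta)$. For any finite sequence $e$ of odd integers, define $\rho(e)=\#\{i<j \mid e_i+e_j=0\}$ and
\begin{align*}
D(e)=\sum_{i\leq j}h\left(\frac{e_i+e_j}{2}\right)+\sum_{i<j}h\left(-\frac{e_i+e_j}{2}\right)-\sum_{i,j}h\left(\frac{e_i-e_j}{2}\right).
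\end{align*}
When $e$ is the type of a pair, we also put $c(e)=d(d+3)/2-D(e)+\rho(e)$.

\begin{proposition}\label{prop:mass}
Let $\cP$ be a set of pairs of type $e$. Let $\pi$ be the proportion of matrices of type $e$ which are associated with a member of $\cP$. Then
\begin{align*}
\#\cP\leq\pi\cdot\frac{q^{d(d+3)/2-c(e)}}{\prod_b\gamma_{n_b}}.
\end{align*}
\end{proposition}

\begin{proof}
Fix a pair of type $e$. By Lemma~\ref{lemma:dixon}, there is a minimal resolution $0\to F_1\to F_0\to\Gamma\to 0$, in which $F_0$ has generators of degrees $(3-e_i)/2$ and $F_1$ has generators of degrees $(3+e_i)/2$. All maps below have degree $0$.

There are $q-1$ choices of $\varphi$. A choice of $(s_i)$ is a surjection $F_0\to\Gamma$. Each surjection has $\#\Hom(F_0,F_1)$ lifts to an endomorphism of $F_0$, and the endomorphisms which arise are exactly the automorphisms. An endomorphism is invertible if and only if its constant diagonal blocks, of sizes $n_b$, are invertible. So the number of choices of $(s_i)$ is
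\begin{align*}
\frac{\#\Aut F_0}{\#\Hom(F_0,F_1)}=q^{\sum_{i,j}h((e_i-e_j)/2)-\sum_{i,j}h(-(e_i+e_j)/2)}\prod_b\gamma_{n_b}.
\end{align*}
Each $A_{ij}$ with $i\leq j$ can be changed by any element of $fS_{-(e_i+e_j)/2}$, which gives $q^{\sum_{i\leq j}h(-(e_i+e_j)/2)}$ choices of $A$.

The matrix $M$ determines $A$. It determines $(s_i)$ up to an automorphism of $\Gamma$, that is, up to $\bF_q^{\ast}$, and these data determine $\varphi$. Thus each $M$ arises from at most $q-1$ choices, and the pair has at least
\begin{align*}
q^{\sum_{i,j}h((e_i-e_j)/2)-\sum_{i<j}h(-(e_i+e_j)/2)}\prod_b\gamma_{n_b}
\end{align*}
associated matrices. Different pairs of type $e$ have no associated matrix in common, since $C$ and $\theta$ are recovered from the determinant and the cokernel. The total number of matrices of type $e$ is $q^{\sum_{i\leq j}h((e_i+e_j)/2)-\rho(e)}$, and the proposition follows.
\end{proof}

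We will test the smoothness of a determinant as follows.

\begin{lemma}\label{lemma:jacobi}
Let $M$ be a symmetric matrix over $S$, and let $P\in K^3$ for a field $K\supseteq\bF_q$. If $\dim\ker M(P)\geq 2$, then $\det M$ and its first partial derivatives vanish at $P$. If $\ker M(P)=Kv$ with $v\neq 0$, then there is $c\in K^{\ast}$ such that
\begin{align*}
(\partial\det M)(P)=c\,v^T(\partial M)(P)\,v \quad\text{for all } \partial\in\{\partial_x,\partial_y,\partial_z\}.
\end{align*}
\end{lemma}

\begin{proof}
We have $\partial\det M=\operatorname{tr}(\operatorname{adj}(M)\,\partial M)$. In the first case, $\operatorname{adj}M(P)=0$. In the second case, $\operatorname{adj}M(P)$ is symmetric with image $Kv$, so it equals $c\,vv^T$ for some $c\neq 0$.
\end{proof}

\subsection{The canonical theta characteristic.}\label{subsect:canonical}
Assume in this subsection that $q$ is even. Let $u\in\bF_q(C)$ be a non-square. Every rational function can be written as $s_0^2+s^2u$, so the exact rational differentials are those of the form $s^2\,du$. The divisor of $du$ equals $2E$ for a divisor $E$, because the derivative of a Laurent series involves only even powers. The line bundle $\theta_C=\cO_C(E)$ is independent of $u$; it is Mumford's \textbf{canonical theta characteristic} \cite[p.~191]{Mum71}. The map $s\mapsto s^2\,du$ is a bijection from $H^0(C,\theta_C)$ to the regular exact differentials, so
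\begin{align}\label{eq:a-number}
a(C)=\dim H^0(C,\theta_C).
\end{align}

Let $\nabla=\partial_x\partial_y\partial_z$. This operator kills a monomial unless its three exponents are odd. It commutes with multiplication by squares, and its image consists of squares.

\begin{lemma}\label{lemma:canonical}
Suppose that all entries of the type of $(C,\theta_C)$ are positive. Then every associated matrix $M$ satisfies $\nabla M_{ii}=0$ for all $i$.
\end{lemma}

\begin{proof}
We work on the chart $z=1$. After interchanging $x$ and $y$ if necessary, $f_y$ is nonzero on $C$, and the isomorphism $\cO_C(d-3)\cong\omega_C$ is given by $G\mapsto G\,dx/f_y$. Up to a scalar, $\varphi$ sends $s\otimes s$ to $s^2\,du$. Hence $A_{jj}\,dx/f_y$ is exact for each $j$. By the formula of St\"ohr and Voloch \cite{SV87}, the Cartier operator sends $G\,dx/f_y$ to $(\partial_x\partial_y(fG))^{1/2}\,dx/f_y$. Therefore $\partial_x\partial_y(fA_{jj})$ vanishes on $C$.

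The form $fA_{jj}$ has odd degree $2d-e_j$. So if the exponents of $x$ and $y$ in one of its monomials are odd, then the exponent of $z$ is odd too. Thus $\partial_x\partial_y(fA_{jj})$ and $\nabla(fA_{jj})$ agree on the chart. The latter is the square of a form of degree less than $d$, and this form vanishes on $C$. We conclude that $\nabla(fA_{jj})=0$.

Now take the $i$-th diagonal entry of $fM=MAM$. The cross terms cancel in characteristic $2$, which leaves
\begin{align*}
f^2M_{ii}=\sum_j M_{ij}^2\,fA_{jj}.
\end{align*}
Applying $\nabla$ gives $f^2\,\nabla M_{ii}=0$.
\end{proof}

\section{Reduction to the standard types}\label{sect:standard}

For $0\leq r\leq d/3$, let $e^{(r)}$ be the sequence with $d-3r$ entries equal to $1$ and $r$ entries equal to $3$. We call these types \textbf{standard}. For a pair of type $e^{(r)}$, the module $\Gamma$ has $r$ minimal generators in degree $0$ and none in negative degree, so $\dim H^0(C,\theta)=r$. Another special type is the one-term sequence $(d)$. In that case $\Gamma$ is cyclic, $d$ is odd, and $\theta=\cO_C((d-3)/2)$. We now show that all remaining types are rare.

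\begin{theorem}\label{thm:rare}
The number of pairs whose type is neither standard nor $(d)$ is $O(dq^{-d/4}\,\#\cC_d)$.
\end{theorem}

The proof has two steps. We first use the smoothness of $C$ to restrict the possible types. We then compute $c(e)$ and sum the bound in Proposition~\ref{prop:mass}.

\subsection{Restrictions on the type.}
Let $e$ be the type of a pair, and write its largest entry as $2\ell+1$, where $\ell\geq 0$. For $a\geq 0$, define
\begin{align*}
p_a=\#\{i \mid e_i\geq 2a+1\},\qquad u_a=\#\{i \mid e_i\leq -2a-1\},\qquad m_a=p_a-u_a.
\end{align*}
Since $\sum e_i=d$, we have
\begin{align}\label{eq:sum-m}
m_0+2\sum_{a\geq 1}m_a=d.
\end{align}

\begin{lemma}\label{lemma:restrictions}
If $u_a\geq 1$, then $p_{a+1}\geq u_a+2$. Consequently:
\begin{enumerate}
\item\label{item:range} $u_a=0$ for $a\geq\ell$, and $m_a=0$ for $a>\ell$;
\item\label{item:positive} $m_a\geq 1$ for $0\leq a\leq\ell$, and if $m_a=1$, then $e$ has exactly one entry of absolute value at least $2a+1$;
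\item\label{item:negative} $n_{-2a-1}\leq m_{a+1}-1$ for $0\leq a<\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be an associated matrix, and let $I=\{i \mid e_i\leq -2a-1\}$ be nonempty. The rows indexed by $I$ are supported on the $p_{a+1}$ columns with $e_j\geq 2a+3$. Suppose that $p_{a+1}\leq u_a+1$. Then the $u_a\times u_a$ minors of these rows generate a homogeneous ideal inside $\fm$, which has height at most $2$ by the standard bound for determinantal ideals \cite[Theorem 13.10]{Mat86}. So these rows are linearly dependent at some $P\in\bP^2(\overline{\bF}_q)$. By symmetry, $\ker M(P)$ contains a nonzero vector $v$ supported on $I$. The $I\times I$ block of $M$ is identically zero, so $v^T(\partial M)v=0$ for every partial derivative $\partial$. By Lemma~\ref{lemma:jacobi}, the curve $C$ is singular at $P$, a contradiction.

Part (\ref{item:range}) follows because $p_{\ell+1}=0$. For the other parts, let $0\leq a\leq\ell$. If $u_a\geq 1$, then $m_a\geq p_{a+1}-u_a\geq 2$ and $m_{a+1}\geq u_a+2-u_{a+1}=n_{-2a-1}+2$. If $u_a=0$, then $m_a=p_a\geq 1$ and $n_{-2a-1}=0$. This gives (\ref{item:positive}) and (\ref{item:negative}).
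\end{proof}

\begin{lemma}\label{lemma:codimension}
With the notation above,
\begin{align*}
c(e)=\rho(e)+\sum_{a=1}^{\ell}\left(\binom{m_a}{2}+m_a\sum_{b=2-a}^{a-1}(m_{|b|}-1)\right).
\end{align*}
In particular, $c(e^{(r)})=\binom{r}{2}$.
\end{lemma}

\begin{proof}
We first check that $D(e)$ does not change when two entries $b,-b$ are appended to $e$. For each old entry $e_j$, the first two sums in $D$ together gain the four terms $h((\pm b\pm e_j)/2)$, and so does the third sum. The terms involving only new entries add $h(b)+h(-b)+2$ to the first two sums together, and the same amount to the third. Hence $D(e)$ depends only on the differences
\begin{align*}
n_{2a+1}-n_{-2a-1}=m_a-m_{a+1}\qquad(a\geq 0).
\end{align*}

Let $w_1,\ldots,w_d$ be a list in which each integer $a\in[-\ell,\ell]$ occurs $m_{|a|}$ times; its length is $d$ by \eqref{eq:sum-m}. The sequence $(2w_i+1)$ has the same differences as $e$. Since the list is symmetric under negation, we obtain
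\begin{align*}
D(e)=\sum_{i\leq j}h(w_i+w_j+1)+\sum_{i<j}h(w_i+w_j-1)-\sum_{i,j}h(w_i+w_j).
\end{align*}
Write $t_+=\max(t,0)$. Then $h(t+1)-h(t)=(t+2)_+$, and $h(t+1)-2h(t)+h(t-1)$ equals $1$ for $t\geq -1$ and $0$ otherwise. Using the symmetry once more,
\begin{align*}
D(e)&=\sum_i(2w_i+2)_+ +\#\{i<j \mid w_i+w_j\geq -1\}\\
&=2d+\sum_i(2w_i-2)_+ +\binom{d}{2}-\#\{i<j \mid w_i+w_j\geq 2\}.
\end{align*}
As $2d+\binom{d}{2}=d(d+3)/2$, this says that
\begin{align*}
c(e)-\rho(e)=\#\{i<j \mid w_i+w_j\geq 2\}-\sum_{a=1}^{\ell}m_a(2a-2).
\end{align*}
Among the $i<j$ counted here, exactly $\binom{m_a}{2}+m_a\sum_{b=2-a}^{a-1}m_{|b|}$ satisfy $\max(w_i,w_j)=a$. The inner sum has $2a-2$ terms, which gives the formula.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rare}.}
By \eqref{eq:poonen} and Proposition~\ref{prop:mass} with $\pi\leq 1$, it suffices to prove that
\begin{align}\label{eq:sum-over-types}
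\sum_e\frac{q^{-c(e)}}{\prod_b\gamma_{n_b}}=O(dq^{-d/4}),
\end{align}
where $e$ runs over the types of pairs which are neither standard nor $(d)$. Such a type has $\ell\geq 1$ by Lemma~\ref{lemma:restrictions}(\ref{item:range}).

Suppose that $\ell=1$. The entries of $e$ lie in $\{-1,1,3\}$. Put $r=n_3=m_1$ and $u=n_{-1}$. Then $1\leq u<r\leq d$ and $n_1=d-3r+u$, so $c(e)=\binom{r}{2}+u(d-3r+u)$, with both terms non-negative. The second term is at least $d/2$ if $r\leq d/6$. The first is at least $d/2$ if $r>d/6$, since $d$ is large. These types contribute $O(d^2q^{-d/2})$ to \eqref{eq:sum-over-types}.

Suppose now that $\ell\geq 2$, and put $k_a=m_a-1\geq 0$ for $0\leq a\leq\ell$. Since $e\neq(d)$, Lemma~\ref{lemma:restrictions}(\ref{item:positive}) gives $k_0\geq 1$. By Lemma~\ref{lemma:codimension},
\begin{align}\label{eq:c-lower}
c(e)\geq\sum_{a=1}^{\ell}k_a+\sum_{a=2}^{\ell}\sum_{b=0}^{a-1}k_b=(\ell-1)k_0+\sum_{a=1}^{\ell}(\ell-a+1)k_a.
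\end{align}
We have $(\ell-1)k_0\geq\ell-2+k_0$, while \eqref{eq:sum-m} reads $d=2\ell+1+k_0+2\sum_{a=1}^{\ell}k_a$. Hence $c(e)\geq(d-4)/2$. Averaging this with \eqref{eq:c-lower},
\begin{align*}
c(e)\geq\frac{d-4}{4}+\frac{1}{2}\sum_{a=1}^{\ell}(\ell-a+1)k_a.
\end{align*}

Fix $\ell$ and $k_1,\ldots,k_\ell$; together with $d$, they determine $k_0$. The type is then determined by the numbers $n_{-2a-1}$, so Lemma~\ref{lemma:restrictions}(\ref{item:negative}) leaves at most $\prod_{a=1}^{\ell}(k_a+1)$ possibilities. If $1\leq a<\ell$ and $k_a=0$, then neither of $\pm(2a+1)$ occurs in $e$, by Lemma~\ref{lemma:restrictions}(\ref{item:positive}). Therefore
\begin{align*}
\prod_b\gamma_{n_b}^{-1}\leq 4^3\cdot 16^{\#\{1\leq a\leq\ell \,\mid\, k_a\geq 1\}}.
\end{align*}
There are fewer than $d$ values of $\ell$. Writing $j=\ell-a+1$, we see that the types with $\ell\geq 2$ contribute at most
\begin{align*}
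64\,d\,q^{-(d-4)/4}\prod_{j\geq 1}\left(1+16\sum_{k\geq 1}(k+1)q^{-jk/2}\right).
\end{align*}
The infinite product converges, and \eqref{eq:sum-over-types} follows. \qed

\section{Computing local densities}\label{sect:local}

Fix $r\geq 0$ and a symmetric $r\times r$ matrix $G$ of cubic forms. Throughout this section,
\begin{align*}
M=\begin{pmatrix}L & R\\ R^T & G\end{pmatrix}
\end{align*}
is a random matrix of size $N=n+r$. Here $L$ is a uniformly random symmetric $n\times n$ matrix of linear forms, and $R$ is an independent uniformly random $n\times r$ matrix of quadratic forms. We aim at the following estimate.

\begin{theorem}\label{thm:sieve}
For every configuration $\tau$,
\begin{align*}
\limsup_{n\to\infty}\Prob\big(\det M\text{ defines a smooth curve satisfying }\tau\big)\leq\nu(\tau)\,(1-q^{-2})(1-q^{-3})\,\gamma_\infty\,\alpha(q).
\end{align*}
\end{theorem}

In Poonen's sieve \cite{Poo04}, conditions at distinct points are independent because forms of large degree interpolate arbitrary Taylor data. The entries of $M$ have bounded degree, so we need another source of independence. We obtain it by computing moments of the kernels of $M$, in the spirit of Wood's work on symmetric integer matrices \cite{Woo17}.

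\subsection{Joint moments of the kernels.}
For each closed point $P$, fix a coordinate vector in $K_P^3$ with one entry equal to $1$, and use it to evaluate polynomials at $P$. Let $\partial_1,\partial_2$ be the derivatives with respect to the other two variables. For $v\in K_P^N$, put
\begin{align*}
\delta_P(v)=\big(v^T(\partial_1M)(P)\,v,\ v^T(\partial_2M)(P)\,v\big)\in K_P^2.
\end{align*}

\begin{lemma}\label{lemma:moments}
Let $T\subseteq\Sigma$ be finite sets of closed points. Fix integers $k_P\geq 0$ for $P\in\Sigma$, with $k_P\geq 1$ for $P\in T$, and vectors $c_P\in K_P^2$ for $P\in T$. Let $X$ be the number of families $(v_{P,1},\ldots,v_{P,k_P})_{P\in\Sigma}$ such that $v_{P,1},\ldots,v_{P,k_P}$ are linearly independent vectors in $\ker M(P)$ for each $P\in\Sigma$, and $\delta_P(v_{P,1})=c_P$ for each $P\in T$. Then
\begin{align*}
\lim_{n\to\infty}\bE(X)=\prod_{P\in\Sigma}q_P^{\binom{k_P}{2}}\prod_{P\in T}q_P^{-2}.
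\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal{K}=\prod_{P\in\Sigma}K_P$ and $\Omega=\prod_{P\in\Sigma}K_P^{k_P}$, and put $m=\dim_{\bF_q}\Omega$. Then $\Omega$ is a $\mathcal{K}$-module, on which $S$ acts by evaluation. A family of vectors $v_{P,l}\in K_P^N$ amounts to a sequence $\omega_1,\ldots,\omega_N\in\Omega$, where $\omega_j$ lists the $j$-th coordinates. The linear independence condition says that the $\omega_j$ generate $\Omega$ over $\mathcal{K}$, and we consider only such families. The kernel conditions say that
\begin{align}\label{eq:rows}
\sum_{j=1}^N M_{ij}\,\omega_j=0\qquad(1\leq i\leq N).
\end{align}
Let $\Lambda$ be the $\bF_q$-span of $\omega_1,\ldots,\omega_n$, and let $\lambda=\dim\Lambda$. The law of $M$ is invariant under $M\mapsto U^TMU$ for $U\in\GL_n(\bF_q)\times\{I_r\}$. So, when computing the probability that a given family is counted by $X$, we may assume that $\omega_1,\ldots,\omega_\lambda$ is a basis of $\Lambda$ and that $\omega_{\lambda+1}=\cdots=\omega_n=0$.

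Write $S_1\Lambda=x\Lambda+y\Lambda+z\Lambda$. We claim that $\dim S_1\Lambda\geq\lambda$, and that equality forces $\Lambda$ to be a $\mathcal{K}$-submodule. To see this, extend scalars to $\overline{\bF}_q$, so that $\mathcal{K}$ becomes the algebra of functions on the geometric points above $\Sigma$. A linear form $t$ which vanishes at none of these points acts invertibly, and $t\Lambda\subseteq S_1\Lambda$. If equality holds, then $\Lambda$ is stable under $x/t$, $y/t$ and $z/t$. These functions separate the points, so they generate the algebra. This proves the claim.

\emph{Families with $\lambda<m$.} Let $W=S_1\Lambda+\sum_{j>n}S_2\,\omega_j$. If $\dim W\leq\lambda$, then $W=\Lambda$ is a submodule by the claim. Since $S_2$ generates the unit ideal of $\mathcal{K}$, this submodule contains every $\omega_j$, which contradicts $\lambda<m$. So $\dim W\geq\lambda+1$. For $\lambda<i\leq n$, the left sides of \eqref{eq:rows} depend on disjoint sets of entries, and each is uniformly distributed on $W$. The family is therefore counted with probability at most $q^{-(\lambda+1)(n-\lambda)}$. There are $O(q^{\lambda n})$ families with a given $\lambda$, so these families contribute $O(q^{-n})$ to $\bE(X)$.

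\emph{Families with $\lambda=m$.} There are $(1+o(1))q^{mN}$ of these. Let $B$ be the upper left $m\times m$ block of $M$. The equations \eqref{eq:rows} with $i>m$ do not involve $B$. The partial sums $\sum_{j\leq m}M_{ij}\omega_j$ for $i>m$ are uniform on $S_1\Omega=\Omega$, and they are independent of each other and of the entries $M_{ij}$ with $i,j>m$. So these equations hold with probability $q^{-m(N-m)}$. Fix the entries outside $B$ so that they hold. What remains is a system of affine-linear equations in $B$ over $\bF_q$, whose solvability and rank can be determined over $\overline{\bF}_q$.

Let $v_1,\ldots,v_m\in\overline{\bF}_q^{\,N}$ be the images of the vectors $v_{P,l}$ under all $\bF_q$-embeddings $K_P\to\overline{\bF}_q$, and let $P_a$ be the geometric point corresponding to $v_a$. Let $v_a'$ consist of the first $m$ coordinates of $v_a$. Because $\omega_1,\ldots,\omega_m$ is a basis of $\Omega$, the $v_a'$ form a basis of $\overline{\bF}_q^{\,m}$. Hence the linear forms $B_{ab}'=(v_a')^TBv_b'$, for $a\leq b$, can be chosen freely, and they determine $B$. The polynomial $H_{ab}=v_a^TMv_b=H_{ba}$ is the sum of $B_{ab}'$ and a fixed polynomial.

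The vector $M(P_a)v_a$ is supported on the first $m$ coordinates, so it is zero if and only if $H_{ab}(P_a)=0$ for all $b$. Thus the remaining equations in \eqref{eq:rows} say that
\begin{align*}
H_{ab}(P_a)=H_{ab}(P_b)=0\qquad(a\leq b).
\end{align*}
These are two independent conditions on $B'_{ab}$ if $P_a\neq P_b$, and one condition if $P_a=P_b$. If $v_a$ comes from $v_{P,1}$ with $P\in T$, then $\partial_1H_{aa}$ and $\partial_2H_{aa}$ are also prescribed at $P_a$, giving three independent conditions on $B'_{aa}$ in all. The system is therefore solvable, and its rank is
\begin{align*}
m'=m^2-\sum_{P\in\Sigma}\binom{k_P}{2}\deg P+2\sum_{P\in T}\deg P.
\end{align*}
These families contribute $(1+o(1))\,q^{mN}q^{-m(N-m)}q^{-m'}=(1+o(1))\,q^{m^2-m'}$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sieve}.}
Let $\qbinom{\kappa}{k}_Q$ be the number of $k$-dimensional subspaces of $\bF_Q^{\kappa}$. Fix an even integer $s\geq 0$, and define
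\begin{align*}
\Phi_Q(\kappa)=\sum_{k=0}^{s}(-1)^kQ^{\binom{k}{2}}\qbinom{\kappa}{k}_Q.
\end{align*}
Then $\Phi_Q(0)=1$. For $\kappa\geq 1$, the rule $\qbinom{\kappa}{k}_Q=Q^k\qbinom{\kappa-1}{k}_Q+\qbinom{\kappa-1}{k-1}_Q$ makes the sum telescope, and $\Phi_Q(\kappa)=Q^{\binom{s+1}{2}}\qbinom{\kappa-1}{s}_Q\geq 0$.

Let $\tau$ be a configuration on $\Sigma$, and let $T\subseteq\Sigma$ be the set of points at which it prescribes a tangent line. For $P\in T$, let $\Delta_P\subset K_P^2$ be the set of the $q_P-1$ nonzero gradients which give this line. Put $\kappa_P=\dim\ker M(P)$, and define
\begin{align*}
Y_P=\Phi_{q_P}(\kappa_P)\quad\text{for }P\notin T,\qquad
Y_P=\sum_{\substack{\text{lines }K_Pv\,\subseteq\,\ker M(P)\\ \delta_P(v)\in\Delta_P}}\Phi_{q_P}(\kappa_P-1)\quad\text{for }P\in T.
\end{align*}
Each $Y_P$ is non-negative. By Lemma~\ref{lemma:jacobi}, it equals $1$ if $\det M$ satisfies the local condition at $P$. Hence
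\begin{align*}
\Prob(\det M\text{ satisfies }\tau)\leq\bE\Big(\prod_{P\in\Sigma}Y_P\Big).
\end{align*}

To evaluate the right side, write $Q=q_P$ and $g_k=\#\GL_k(\bF_Q)$. The number $\qbinom{\kappa_P}{k}_Q$ is the number of independent $k$-tuples in $\ker M(P)$, divided by $g_k$. For $P\in T$, the sum of $\qbinom{\kappa_P-1}{k}_Q$ over the lines above is the number of independent $(k+1)$-tuples in $\ker M(P)$ whose first vector has $\delta_P\in\Delta_P$, divided by $(Q-1)Q^kg_k$. So $\prod_P Y_P$ is a fixed finite linear combination of the variables in Lemma~\ref{lemma:moments}. In the limit, the two quantities just described contribute the factors
\begin{align*}
\frac{Q^{\binom{k}{2}}}{g_k}\qquad\text{and}\qquad\frac{(Q-1)\,Q^{\binom{k+1}{2}-2}}{(Q-1)Q^kg_k}=Q^{-2}\cdot\frac{Q^{\binom{k}{2}}}{g_k},
\end{align*}
respectively. Since $g_k=Q^{k^2}\prod_{i=1}^k(1-Q^{-i})$, we get
\begin{align*}
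\lim_{n\to\infty}\bE\Big(\prod_{P\in\Sigma}Y_P\Big)=\prod_{P\in T}q_P^{-2}\prod_{P\in\Sigma}\left(\sum_{k=0}^{s}\frac{(-q_P^{-1})^k}{\prod_{i=1}^k(1-q_P^{-i})}\right).
\end{align*}
As $s\to\infty$, the inner sum tends to $\alpha(q_P)$ by \eqref{eq:euler}. Comparing with the definition of $\nu(\tau)$, we deduce that
\begin{align}\label{eq:finite-sieve}
\limsup_{n\to\infty}\Prob(\det M\text{ satisfies }\tau)\leq\nu(\tau)\prod_{P\in\Sigma}\beta(q_P),
\end{align}
where
\begin{align*}
\beta(Q)=(1+Q^{-1}+Q^{-2})\,\alpha(Q)=(1-Q^{-3})\prod_{i\geq 3\text{ odd}}(1-Q^{-i}).
\end{align*}

Now let $\Sigma'\supseteq\Sigma$ be finite. A smooth curve which satisfies $\tau$ also satisfies some extension of $\tau$ to $\Sigma'$, and the weights of these extensions add up to $\nu(\tau)$. Applying \eqref{eq:finite-sieve} to each extension bounds the limit superior in the theorem by $\nu(\tau)\prod_{P\in\Sigma'}\beta(q_P)$. We let $\Sigma'$ exhaust the closed points. For $i\geq 3$, we have
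\begin{align*}
\prod_P(1-q_P^{-i})=\zeta_{\bP^2}(i)^{-1}=(1-q^{-i})(1-q^{1-i})(1-q^{2-i}).
\end{align*}
The product of these quantities over all odd $i\geq 3$ is $\alpha(q)\prod_{j\geq 2}(1-q^{-j})$. Multiplying by $\zeta_{\bP^2}(3)^{-1}$ gives
\begin{align*}
\prod_P\beta(q_P)=(1-q^{-2})(1-q^{-3})\,\gamma_\infty\,\alpha(q),
\end{align*}
which finishes the proof. \qed

\section{Proof of the upper bounds}\label{sect:upper}

Let $\Theta_d(r)$ be the number of pairs of type $e^{(r)}$, divided by $\#\cC_d$; it is $0$ if $r>d/3$. By Proposition~\ref{prop:mass}, Lemma~\ref{lemma:codimension} and \eqref{eq:poonen}, any set $\cP$ of pairs of this type satisfies
\begin{align}\label{eq:standard-count}
\frac{\#\cP}{\#\cC_d}\leq(1+o(1))\,\frac{\pi\,q^{-\binom{r}{2}}}{(1-q^{-2})(1-q^{-3})\,\gamma_{d-3r}\,\gamma_r},
\end{align}
where $\pi$ is as in Proposition~\ref{prop:mass} and the $o(1)$ does not depend on $r$. In particular, uniformly in $r$ and in large $d$,
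\begin{align}\label{eq:uniform}
\Theta_d(r)=O\big(q^{-\binom{r}{2}}\big).
\end{align}
For fixed $r$, the sieve gives a sharper bound.

\begin{proposition}\label{prop:upper}
Fix $r\geq 0$.
\begin{enumerate}
\item\label{item:all} For every $q$, we have $\limsup_{d\to\infty}\Theta_d(r)\leq q^r\sigma_r$.
\item\label{item:even} If $q$ is even, then for every configuration $\tau$,
\begin{align*}
\limsup_{d\to\infty}\mu_d\big((C,\theta_C)\text{ has type }e^{(r)}\text{ and $C$ satisfies }\tau\big)\leq\sigma_r\,\nu(\tau).
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
A uniformly random matrix of type $e^{(r)}$, conditioned on its cubic block $G$, is the matrix of Section~\ref{sect:local} with $n=d-3r$. The set of possible $G$ is finite and does not depend on $d$.

For (\ref{item:all}), let $\cP$ consist of all pairs of type $e^{(r)}$. The determinant of an associated matrix defines a smooth curve, so Theorem~\ref{thm:sieve} with $\Sigma=\emptyset$ gives
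\begin{align*}
\limsup_{d\to\infty}\pi\leq(1-q^{-2})(1-q^{-3})\,\gamma_\infty\,\alpha(q).
\end{align*}
By \eqref{eq:standard-count}, we get $\limsup\Theta_d(r)\leq\alpha(q)q^{-\binom{r}{2}}/\gamma_r=q^r\sigma_r$.

For (\ref{item:even}), let $\cP$ consist of the pairs $(C,\theta_C)$ in question. By Lemma~\ref{lemma:canonical}, in an associated matrix the coefficient of $xyz$ is zero in each of the $r$ diagonal entries of $G$. A proportion $q^{-r}$ of all blocks $G$ have this property. Applying Theorem~\ref{thm:sieve} to $\tau$ and to each such $G$ multiplies the previous bound by $q^{-r}\nu(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
We first recall why every $C\in\cC_d$ has a theta characteristic. For even $q$, take $\theta_C$. For odd $q$, the geometric theta characteristics correspond Galois-equivariantly to the quadratic forms on $\Jac(C)[2]$ whose polar form is the Weil pairing \cite{Mum71}, and we argue as in \cite{Ati71}. Let $\psi$ be such a form, and let $F$ be the Frobenius. Then $\psi\circ F-\psi$ is linear and vanishes on $\ker(F-1)$, so it equals $\xi\circ(F-1)$ for a linear form $\xi$. The form $\psi-\xi$ is fixed by $F$, and the corresponding class comes from a line bundle on $C$ because $\operatorname{Br}(\bF_q)=0$.

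It follows that $\#\Jac(C)(\bF_q)[2]$ is the number of theta characteristics on $C$. The type $(d)$ accounts for one of them if $d$ is odd, and for none if $d$ is even. By Theorem~\ref{thm:rare}, the average number of the others is $\sum_r\Theta_d(r)+o(1)$. The bound \eqref{eq:uniform} allows us to take the limit superior term by term, so Proposition~\ref{prop:upper}(\ref{item:all}) and \eqref{eq:total-mass} give
\begin{align*}
\limsup_{d\to\infty}\sum_{r\geq 0}\Theta_d(r)\leq\sum_{r\geq 0}q^r\sigma_r=2,
\end{align*}
which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonvanishing}]
Suppose that $\zeta_C(1/2)=0$, so that $\sqrt q$ is an eigenvalue of the Frobenius $F$ on the $2$-adic Tate module $V$ of $\Jac(C)$. Since $F$ is a semisimple symplectic similitude with multiplier $q$, the corresponding eigenspace has even dimension.

If $q$ is a square, then $\ker(F-\sqrt q)$ is a direct summand of $V$ of rank at least $2$, on which $F\equiv 1\pmod 2$. If $q$ is not a square, then $\sqrt q$ and $-\sqrt q$ have the same multiplicity. In that case $\ker(F^2-q)$ is a direct summand of rank at least $4$, on which $(F-1)^2\equiv 0\pmod 2$. In both cases $F$ fixes a subspace of $V/2V$ of dimension at least $2$, so $\#\Jac(C)(\bF_q)[2]\geq 4$. The average in Theorem~\ref{thm:torsion} is therefore at least $1+3\mu_d(\zeta_C(1/2)=0)$, and the corollary follows.
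\end{proof}

\section{Existence of the limit}\label{sect:limit}

It remains to turn the upper bounds into equalities when $q$ is even. The point is that each curve has exactly one canonical theta characteristic.

\begin{proof}[Proof of Theorems~\ref{thm:refined} and~\ref{thm:main}]
If $(C,\theta_C)$ has type $(d)$, then an associated matrix is a nonzero scalar multiple of $f$, and Lemma~\ref{lemma:canonical} gives $\nabla f=0$. This imposes $h((d-3)/2)$ independent linear conditions on $f$, so by \eqref{eq:poonen} it happens with probability $o(1)$. Together with Theorem~\ref{thm:rare}, this shows that $(C,\theta_C)$ has standard type with probability $1-o(1)$.

Fix $\Sigma$. For each configuration $\tau$ on $\Sigma$, let $x_d(r,\tau)$ be the probability appearing in Proposition~\ref{prop:upper}(\ref{item:even}). If $(C,\theta_C)$ has type $e^{(r)}$, then $a(C)=r$ by \eqref{eq:a-number}. Therefore
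\begin{align*}
\mu_d\big(a(C)=r\text{ and $C$ satisfies }\tau\big)=x_d(r,\tau)+o(1)
\quad\text{and}\quad
\sum_{r',\tau'}x_d(r',\tau')=1-o(1).
\end{align*}
Since $x_d(r',\tau')\leq\Theta_d(r')$, the bound \eqref{eq:uniform} again allows us to take the limit superior term by term. Using Proposition~\ref{prop:upper}(\ref{item:even}) and \eqref{eq:total-mass}, we obtain
\begin{align*}
\liminf_{d\to\infty}x_d(r,\tau)\geq 1-\sum_{(r',\tau')\neq(r,\tau)}\sigma_{r'}\,\nu(\tau')=\sigma_r\,\nu(\tau).
\end{align*}
This matches the upper bound in Proposition~\ref{prop:upper}(\ref{item:even}), so $x_d(r,\tau)\to\sigma_r\,\nu(\tau)$. This proves Theorem~\ref{thm:refined}, and taking $\Sigma=\emptyset$ gives Theorem~\ref{thm:main}.
\end{proof}

\end{document}
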